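\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Smooth rigidity for $C^0$ symplectic conjugacies]{Smooth rigidity for $C^0$ symplectic conjugacies of Anosov symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a symplectic homeomorphism which conjugates two smooth Anosov symplectomorphisms is a $C^\infty$ symplectomorphism. This extends a classical rigidity theorem for area preserving conjugacies from surfaces to all dimensions. No pinching, bunching or genericity assumption is needed. In the course of the proof we show that symplectic homeomorphisms preserve the areas of small quadrilaterals cut out by two Lagrangian foliations, provided that the leaves and their images are smooth.
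\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2d$. An {\it Anosov symplectomorphism} is a $C^\infty$ diffeomorphism $f\colon M\to M$ which preserves $\omega$ and a splitting $TM=E^u\oplus E^s$ into a uniformly expanded and a uniformly contracted subbundle. These subbundles are Lagrangian and are tangent to the unstable and stable foliations $W^u$ and $W^s$. Two such maps $f_1$ and $f_2$ are {\it conjugate} via a homeomorphism $h$ if $h\circ f_1=f_2\circ h$.

A homeomorphism between symplectic manifolds is called {\it symplectic} if, near every point, it is a uniform limit of smooth symplectic embeddings. By the Gromov--Eliashberg theorem, a diffeomorphism with this property is a symplectomorphism. One would like to know which invariants of smooth symplectic dynamics survive conjugation by symplectic homeomorphisms; for surfaces see~\cite{GG}.

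When $d=1$, a symplectic homeomorphism is the same as a homeomorphism which preserves area and orientation. By the theory of de la Llave, Marco and Moriy\'on, such a conjugacy between Anosov symplectomorphisms is smooth (see~\cite{dlL}). To our knowledge, the corresponding question has been open for every $d\ge2$. We answer it in full.

\begin{theorem}\label{thm_main}
Let $f_i\colon(M_i,\omega_i)\to(M_i,\omega_i)$, $i=1,2$, be Anosov symplectomorphisms which are conjugate via a symplectic homeomorphism $h$. Then $h$ is a $C^\infty$ diffeomorphism and $h^*\omega_2=\omega_1$.
\end{theorem}

The proof for surfaces uses only that $h$ preserves volume. Already in dimension $4$ this is not enough; see Remark~\ref{rem_example}. Moreover, symplectic homeomorphisms are quite flexible in higher dimensions. They can halve the area of a smooth symplectic disc~\cite{BO}, and the Arnold conjecture fails for Hamiltonian homeomorphisms~\cite{BHS}.

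The closest earlier result is due to Gogolev and Rodriguez Hertz~\cite{GRH2}. Their argument shows that $h$ is $C^\infty$ if it is a symplectic $C^1$ diffeomorphism and the maps are {\it $2$-pinched}, that is, for some $n$ the norm of $Df_i^n|_{E^u}$ is everywhere smaller than the square of its conorm. Theorem~\ref{thm_main} requires neither differentiability nor pinching.

The theorem is a combination of two results. By a {\it Lagrangian pair} we mean a pair $(W^u,W^s)$ of topological foliations whose leaves are $C^\infty$ Lagrangian submanifolds tangent to two continuous transverse distributions. For $x\in W^u_\loc(p)$ and $y\in W^s_\loc(p)$ close to $p$, let $[x,y]=W^s_\loc(x)\cap W^u_\loc(y)$. Join the points
$$
p\to y\to[x,y]\to x\to p
$$
by short smooth arcs inside the leaves. Let $A_p(x,y)$ be the integral of a local primitive of $\omega$ over this loop. It does not depend on the arcs, since the leaves are Lagrangian. A homeomorphism $h$ which takes one Lagrangian pair to another {\it matches areas} if every point has a neighborhood in which
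$$
A_{h(p)}(h(x),h(y))=A_p(x,y).
$$

\begin{theorem}[Area Theorem]\label{thm_area}
A symplectic homeomorphism which takes a Lagrangian pair to a Lagrangian pair matches areas.
\end{theorem}

\begin{theorem}\label{thm_smooth}
A conjugacy between Anosov symplectomorphisms which matches areas is a $C^\infty$ symplectomorphism.
\end{theorem}

A conjugacy takes stable and unstable leaves to stable and unstable leaves, so Theorem~\ref{thm_main} follows at once.

For discs with boundary on a closed Lagrangian submanifold, $C^0$ rigidity of area was proved by Buhovsky and Opshtein for tori~\cite{BO} and by Membrez and Opshtein in general~\cite{MO}. In Theorem~\ref{thm_area} there is no closed Lagrangian, only four Lagrangian discs.

The function $A$ is the analogue of the temporal distance of a contact Anosov flow. The latter was used to prove smoothness of conjugacies by Feldman and Ornstein~\cite{FO} and by Hamenst\"adt~\cite{Ha}, and it underlies the matching functions technique of Gogolev and Rodriguez Hertz~\cite{GRH1}. In these papers the foliations are at least $C^1$. For us $A$ is only H\"older continuous, and we use instead that it is almost bilinear at small scales.

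We record two consequences.

\begin{corollary}\label{cor_data}
Conjugation by a symplectic homeomorphism preserves the Lyapunov exponents of all invariant measures of Anosov symplectomorphisms, as well as the symplectic conjugacy classes of the linearized return maps at periodic points. Any symplectic homeomorphism which commutes with an Anosov symplectomorphism is smooth.
\end{corollary}

\begin{corollary}\label{cor_bilag}
Assume that a symplectic homeomorphism takes two transverse $C^\infty$ Lagrangian foliations to two transverse $C^\infty$ Lagrangian foliations. Then it is a $C^\infty$ symplectomorphism.
\end{corollary}

\subsection{Organization}
Section~2 collects the facts we need about areas, generating functions and rates of contraction. Theorems~\ref{thm_area} and~\ref{thm_smooth} are proved in Sections~3 and~4, which are independent of each other. Section~5 contains the proofs of the corollaries and an example.

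\section{Preliminaries}

We write points of $\R^{2d}$ as $z=(u,s)$ and put $\lambda=s\cdot du$, $\omega_0=d\lambda$.

\subsection{Adapted charts and areas}
We use the following standard facts~\cite{KH}. Local stable and unstable manifolds have uniform $C^k$ bounds for every $k$. The invariant distributions, as well as any conjugacy and its inverse, are H\"older continuous. We fix a common H\"older exponent $\theta\in(0,1)$.

At each point $p$ choose a Darboux chart, of uniform size and with uniform $C^k$ bounds, in which $W^u_\loc(p)=\{s=0\}$ and $W^s_\loc(p)=\{u=0\}$. To obtain it, first make $E^u(p)$ and $E^s(p)$ the coordinate planes. Then straighten the two Lagrangian leaves by shears $(u,s)\mapsto(u,s-\nabla G(u))$ and $(u,s)\mapsto(u-\nabla F(s),s)$. Using these {\it adapted charts}, we regard points of $W^u_\loc(p)$ and $W^s_\loc(p)$, and vectors of $E^u(p)$ and $E^s(p)$, as elements of $\R^d$.

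\begin{lemma}\label{lem_bilinear}
If $r$ is small and $|x|,|y|\le r$, then $|A_p(x,y)-x\cdot y|\le Cr^{2+\theta}$.
\end{lemma}

\begin{proof}
The form $\lambda$ vanishes on the two sides through $p$. The other two sides have length $O(r)$ and lie on graphs with slope $O(r^\theta)$. On the side in $W^u(y)$ we have $s=y+O(r^{1+\theta})$, while $u$ runs from $0$ to $x+O(r^{1+\theta})$. On the side in $W^s(x)$ we have $s=O(r)$, and the total variation of $u$ is $O(r^{1+\theta})$. Integrating $\lambda$ gives the estimate.
\end{proof}

\subsection{Generating functions}\label{sec_gf}
A symplectic embedding of a neighborhood of a closed ball $B\subset\R^{2d}$ into $\R^{2d}$ agrees on $B$ with a compactly supported Hamiltonian diffeomorphism~\cite{EH}.

Let $L$ be the image of $\R^d\times0$ under a compactly supported Hamiltonian diffeomorphism. Then $L$ has a {\it generating function}~\cite{LS,Si}, that is, a smooth function $S(u,\xi)$ on $\R^d\times\R^m$ such that
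\begin{enumerate}
\item $0$ is a regular value of $\partial_\xi S$, and $(u,\xi)\mapsto(u,\partial_uS)$ is a diffeomorphism from $\{\partial_\xi S=0\}$ onto $L$;
\item $S-Q$ has bounded gradient for some nondegenerate quadratic form $Q(\xi)$.
\end{enumerate}
We recall the construction. Factor the diffeomorphism into $C^1$-small maps $(u,s)\mapsto(u',s')$. Each of them is given by $u=u'+\partial_sg(u',s)$, $s'=s+\partial_{u'}g(u',s)$, where $\nabla g$ has compact support. Start with $S=0$, and at each step replace $S$ by $S(u'+v,\xi)-v\cdot s+g(u',s)$, with auxiliary variables $(\xi,v,s)$.

The restriction of $S$ to $\{\partial_\xi S=0\}$ is a primitive of $\lambda|_L$. In the same way, an image $N$ of $0\times\R^d$ has the form $\{(\partial_sT,s):\partial_\eta T=0\}$ for a function $T(s,\eta)$, and $u\cdot s-T$ is a primitive of $\lambda|_N$. Critical points of $S+T-u\cdot s$ correspond bijectively to points of $L\cap N$, and nondegenerate ones correspond to transverse intersections. The critical value is the difference of the two primitives.

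We will need the following standard type of persistence statement.

\begin{lemma}\label{lem_persist}
Let $\Psi_t$, $t\in[0,1]$, be a smooth family of functions on a Euclidean space such that $|\nabla\Psi_t|\ge c>0$ and $|\partial_t\Psi_t|\le C|\nabla\Psi_t|$ outside a compact set. Assume that $|\partial_t\Psi_t|<\delta$ at every critical point of every $\Psi_t$. Assume also that $\Psi_0$ has a nondegenerate critical point with value $v$, and no other critical point with value in $[v-4\delta,v+4\delta]$. Then $\Psi_1$ has a critical value in $[v-2\delta,v+2\delta]$.
\end{lemma}

\begin{proof}
Choose a smooth function $\zeta$ of time and space, with values in $[0,1]$, which equals $1$ near all critical points and has compact support in $\{|\partial_t\Psi_t|<\delta\}$. The time dependent vector field
$$
-(1-\zeta)\,\partial_t\Psi_t\,\frac{\nabla\Psi_t}{|\nabla\Psi_t|^2}
$$
is bounded, and the derivative of $\Psi_t$ along its trajectories is $\zeta\,\partial_t\Psi_t$. So its time one map $\psi$ is a diffeomorphism with $|\Psi_1\circ\psi-\Psi_0|\le\delta$. For $X^a=\{\Psi_0\le a\}$ and $Y^a=\{\Psi_1\circ\psi\le a\}$ we obtain
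$$
(X^{v+\delta},X^{v-3\delta})\subset(Y^{v+2\delta},Y^{v-2\delta})\subset(X^{v+3\delta},X^{v-\delta}).
$$
Morse theory applies, because the gradients are bounded below at infinity. It shows that the composite inclusion induces an isomorphism of nonzero homology groups. Hence the middle pair has nonzero homology, which forces a critical value of $\Psi_1$ in $[v-2\delta,v+2\delta]$.
\end{proof}

\subsection{Rates of contraction}
Let $\mu$ be an ergodic measure of an Anosov symplectomorphism $f$. Let $\Sigma\subset(0,\infty)$ be a finite set which contains its positive Lyapunov exponents. For $w\in\Sigma$ denote by $E^u_w$ and $E^s_w$ the Oseledets spaces, possibly zero, with exponents $w$ and $-w$. Let $\pi^u_w$ and $\pi^s_w$ be the corresponding projections of $E^u$ and $E^s$. By invariance, $\omega(E^u_w,E^s_{w'})=0$ for $w\ne w'$. Hence, in an adapted chart, $\pi^u_w$ is the transpose of $\pi^s_w$.

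The {\it rate} of a point $y\in W^s(p)$ is
$$
\nu(y)=-\limsup_{n\to\infty}\frac1n\log\operatorname{dist}(f^np,f^ny).
$$
It is positive, and it is finite unless $y=p$. Rates on $W^u(p)$ are defined using $f^{-1}$. The next lemma is a form of the strong stable manifold theorem~\cite{R,BP}. We include the usual argument by Perron's method in order to have the exact estimates.

\begin{lemma}\label{lem_pesin}
For every sufficiently small $\eps>0$ there is a function $\ell\ge1$ on an invariant set of full measure such that $\ell(f^{\pm1}p)\le e^\eps\ell(p)$ and the following holds for all $w\in\Sigma$ and $n\ge0$.
\begin{enumerate}
\item $\|\pi^s_w(p)\|\le\ell(p)$, and for $v\in E^s_w(p)$
$$
\ell(p)^{-1}e^{-(w+\eps)n}|v|\le|Df^nv|\le\ell(p)e^{-(w-\eps)n}|v|.
$$
\item If $y\in W^s(p)$ and $y\ne p$, then $\nu(y)\in\Sigma$ and
$$
\limsup_{n\to\infty}\frac1n\log|\pi^s_{\nu(y)}f^ny|=-\nu(y).
$$
\item If $y\in W^s_\loc(p)$, $|y|\le1/\ell(p)$ and $\nu(y)\ge w$, then $|f^ny|\le e^{-(w-\eps)n}$.
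\item If $v\in E^s_w(p)$ and $|v|\le1/\ell(p)$, then there is $y\in W^s_\loc(p)$, independent of $n$, with $\nu(y)\ge w$ and $|f^ny-Df^nv|\le\ell(p)e^{-(w-\eps)n}|v|^2$.
\end{enumerate}
The same holds on unstable leaves for $f^{-1}$.
\end{lemma}

\begin{proof}
Put $\eps'=\eps/3$ and take Lyapunov norms $\|\cdot\|$ on $E^s$~\cite{BP}. For these norms the spaces $E^s_w$ are orthogonal, $Df$ multiplies lengths in $E^s_w$ by a factor between $e^{-w-\eps'}$ and $e^{-w+\eps'}$, and $|v|\le\|v\|\le K(p)|v|$, where $K(f^{\pm1}p)\le e^{\eps'}K(p)$. We take $\ell=C_\eps K^3$ with a large constant $C_\eps$. This gives~(1).

In adapted charts an orbit on the local stable leaves solves
$$
y_{n+1}=Df\,y_n+N_n(y_n),
$$
where $N_n(0)=0$ and $|N_n(y)-N_n(y')|\le C\max(|y|,|y'|)|y-y'|$.

To prove~(2), let $\nu=\nu(y)$ and project this equation to $E^s_w$. The nonlinear term decays with rate at least $2\nu$, and (1) is available for arbitrarily small $\eps$. If $w>\nu$, then summing forward shows that $\pi^s_wy_n$ decays with rate at least $\min(w,2\nu)$. If $w<\nu$, then $\pi^s_wy_n=-\sum_{i\ge n}Df^{n-i-1}\pi^s_wN_i(y_i)$ decays with rate at least $2\nu$. So all components with $w\ne\nu$ decay with a rate strictly larger than $\nu$, and (2) follows.

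Now put $a=w-2\eps'$, and let $\|\mathbf y\|_a=\sup_{n\ge0}e^{an}\|y_n\|$ for a sequence $\mathbf y=(y_n)$. Let $\pi=\sum_{w'\ge w}\pi^s_{w'}$. The number $e^{-a}$ strictly separates the contraction factors of $Df$ on the image of $\pi$ from those on its kernel. Hence, for $\|\mathbf b\|_a<\infty$, the problem $y_{n+1}=Df\,y_n+b_n$, $\pi y_0=v$, has a unique solution of finite norm, namely
$$
y_n=Df^nv+\sum_{i<n}Df^{n-i-1}\pi b_i-\sum_{i\ge n}Df^{n-i-1}(1-\pi)b_i=:Df^nv+(\Gamma\mathbf b)_n.
$$
The norm of $\Gamma$ is bounded independently of $p$. For the rest of this proof, constants may depend on $\eps$.

In~(3) the orbit of $y$ has finite norm. It also contracts at a uniform rate, which we may assume to exceed $\eps'$. Hence $\|N_n(y_n)\|\le CK(p)|y|\,\|y_n\|$, and
$$
\|\mathbf y\|_a\le K(p)|y|+CK(p)|y|\,\|\mathbf y\|_a.
$$
For $|y|\le1/\ell(p)$ this gives $\|\mathbf y\|_a\le1$, which proves~(3).

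In~(4) the map $\mathbf y\mapsto(Df^nv)+\Gamma(N_n(y_n))$ is a contraction of the ball $\|\mathbf y\|_a\le2\|v\|$ into itself, since its Lipschitz constant there is at most $CK(p)\|v\|\le1/2$. Its fixed point is an orbit with
$$
\|\mathbf y-(Df^nv)\|_a\le CK(p)\|v\|^2\le\ell(p)|v|^2.
$$
The rate of this orbit is at least $w-\eps$, and hence at least $w$ by~(2).
\end{proof}

\subsection{Two regularity criteria}
{\it Campanato's criterion}~\cite{Ca}: let $\gamma>0$ be a non-integer. If on every small ball of radius $r$ a continuous function is uniformly within $Cr^\gamma$ of a polynomial of bounded degree, then it is locally $C^\gamma$, with uniform estimates.

{\it Journ\'e's Lemma}~\cite{J}: a function which is uniformly $C^{1+\theta}$ along two transverse continuous foliations with uniformly smooth leaves is $C^{1+\theta}$.

\section{Proof of Theorem~\ref{thm_area}}

The area of a quadrilateral is the difference of the total actions of its two pairs of opposite corners. We connect the two pairs by a rotation in a product space. We then show that the change of action during this rotation is controlled by $C^0$ data.

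\subsection{The quadrilateral}
Choose Darboux charts centered at a given point and at its image, in which the tangent spaces to the leaves at the origin are the coordinate planes. We use primes for objects in the target.

For small $R'$, the local leaves through points near the origin of the target are graphs $s=\nabla G'(u)$ and $u=\nabla F'(s)$ over the closed ball of radius $R'$, with Hessians bounded by $1/4$. Choose a small closed ball $B$ about the origin of the source, of radius $R$, such that
\begin{itemize}
\item the local leaves through points near the origin are graphs of the same kind over the ball of radius $2R$, and $h$ maps them into the above local leaves;
\item on a neighborhood of $B$ the map $h$ is a uniform limit of symplectic embeddings $\phi_k$.
\end{itemize}
Finally, fix $\rho<R'/4$ such that the ball $B'=\{|z|\le4\rho\}$ is contained in $h(\operatorname{int}B)$. By a degree argument, $B'\subset\phi_k(B)$ for large $k$.

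Given $p,x,y$ near the origin, put
$$
L_1=W^u_\loc(p),\quad L_2=W^u_\loc(y),\quad N_1=W^s_\loc(p),\quad N_2=W^s_\loc(x).
$$
Each $L_i$ meets each $N_j$ transversely at a single point $z_{ij}$. Choose primitives of $\lambda$ on the four leaves. Let $a_{ij}$ be the value at $z_{ij}$ of the primitive on $L_i$ minus the primitive on $N_j$. Then
\begin{equation}\label{eq_corners}
A:=A_p(x,y)=a_{11}+a_{22}-a_{12}-a_{21}.
\end{equation}
The same formula holds for $A'=A_{h(p)}(h(x),h(y))$ and the corresponding leaves $L_i'$ and $N_j'$, which are the graphs of $\nabla G_i'$ and $\nabla F_j'$.

\subsection{The rotation}
From now on $u=(u_1,u_2,u_3)$ and $s=(s_1,s_2,s_3)$ belong to $(\R^d)^3$, and $z=(u,s)$. The map
$$
O_1(v_1,v_2,v_3)=(v_2,v_1,-v_3)
$$
comes from an element of $SO(3)$; this is the purpose of the third factor. So it is the endpoint of a path of rotations $O_t=e^{t\Omega}$, $t\in[0,1]$, which we let act on $u$ and $s$ simultaneously. Put
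$$
\bL'=L_1'\times L_2'\times(\R^d\times0),\qquad\bN'=N_1'\times N_2'\times(0\times\R^d).
$$
These are the graphs of the gradients of $G'(u)=G_1'(u_1)+G_2'(u_2)$ and $F'(s)=F_1'(s_1)+F_2'(s_2)$.

Take $p,x,y$ sufficiently close to the origin. Then, by the contraction principle, $\bL'$ and $O_t\bN'$ meet in $\{|z|\le4\rho\}$ at exactly one point $z_t$. This point depends smoothly on $t$ and satisfies $|z_t|<\rho$. It is a critical point of the function $G'(u)+F'(O_t^{-1}s)-u\cdot s$, whose $t$-derivative at a critical point $z$ equals
$$
H(z)=-u\cdot\Omega s.
$$
The critical value is $a'_{11}+a'_{22}$ at $t=0$ and $a'_{12}+a'_{21}$ at $t=1$. Therefore
\begin{equation}\label{eq_intH}
\int_0^1H(z_t)\,dt=-A'.
\end{equation}
By compactness there is $\sigma\in(0,\rho)$ such that, for all $t$,
\begin{equation}\label{eq_shell}
\max\{\operatorname{dist}(z,\bL'),\operatorname{dist}(z,O_t\bN')\}\ge2\sigma\quad\text{if }\rho\le|z|\le3\rho.
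\end{equation}

\subsection{The approximating Lagrangians}
Without changing $L_i\cap B$ and $N_j\cap B$, replace $L_i$ and $N_j$ by graphs of gradients of compactly supported functions on $\R^d$. These graphs are images of the coordinate planes under compactly supported Hamiltonian diffeomorphisms. Extend $\phi_k|_B$ to a compactly supported Hamiltonian diffeomorphism and apply it to the graphs. We obtain Lagrangians $L_i^k$ and $N_j^k$ with generating functions $S_i$ and $T_j$, which depend on $k$. Form the products $\bL^k$ and $\bN^k$ as above.

Since $B'\subset\phi_k(B)$, we have $L_i^k\cap B'\subset\phi_k(L_i\cap B)$, and likewise for $N_j^k$. This has two consequences, in which $o(1)$ refers to $k\to\infty$.
\begin{enumerate}
\item[(a)] The parts of $\bL^k$ and $O_t\bN^k$ in $\{|z|\le4\rho\}$ lie within $o(1)$ of $\bL'$ and $O_t\bN'$, respectively.
\item[(b)] Inside $B'$, the Lagrangians $L_i^k$ and $N_j^k$ meet only at $\phi_k(z_{ij})$, and the intersection is transverse.
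\end{enumerate}
The critical points of
$$
\Phi_t=S_1(u_1,\xi_1)+S_2(u_2,\xi_2)+T_1\big((O_t^{-1}s)_1,\eta_1\big)+T_2\big((O_t^{-1}s)_2,\eta_2\big)-u\cdot s
$$
correspond to the points $z\in\bL^k\cap O_t\bN^k$, and $\partial_t\Phi_t=H(z)$ at each of them. By~(b), each of the functions $\Phi_0$ and $\Phi_1$ has exactly one critical point with $|z|<\rho$, and it is nondegenerate. Denote the two critical values by $c_0$ and $c_1$. Formula~\eqref{eq_corners} shows that $c_0-c_1$ is the area of the $\phi_k$-image of our quadrilateral. Since $\phi_k$ is symplectic,
\begin{equation}\label{eq_c}
c_0-c_1=A.
\end{equation}

\subsection{Localization}
We have no information about the intersections far from the origin. We remove them with one more auxiliary variable. This is a generating function version of the doubling trick from microlocal sheaf theory~\cite{Gu}.

Fix a smooth function $\kappa(z)$ which equals $1$ for $|z|\le2\rho$ and $0$ for $|z|\ge3\rho$. Fix $b\in C_c^\infty(\R)$ such that $\tau-b(\tau)$ has exactly two critical points, both nondegenerate, with values $\pm1$. Take any $\eps>0$ with $\eps\sup|b|\sup|\nabla\kappa|<\sigma$, and put
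$$
\Psi_t=\Phi_t+\eps\big(\tau-\kappa(z)b(\tau)\big)-\int_0^tH(z_{t'})\,dt'.
$$

Consider a critical point of $\Psi_t$. The equation $\partial_\tau\Psi_t=0$ gives $\kappa(z)\ne0$, so $|z|\le3\rho$. The remaining equations say that
$$
(u,\,s+\eps b\,\partial_u\kappa)\in\bL^k,\qquad(u+\eps b\,\partial_s\kappa,\,s)\in O_t\bN^k.
$$
Both of these points are within $\sigma$ of $z$. For large $k$, property~(a) and~\eqref{eq_shell} now force $|z|<\rho$. Thus $\kappa=1$ near $z$, and $z\in\bL^k\cap O_t\bN^k$. Using (a) again, together with compactness, we get $z=z_t+o(1)$ uniformly in $t$. Consequently,
$$
\partial_t\Psi_t=H(z)-H(z_t)=o(1)
$$
at all critical points. Fix $k$ so large that this quantity is less than $\delta=\eps/4$ in absolute value.

We check the remaining hypotheses of Lemma~\ref{lem_persist}. The function $\Psi_t$ differs from a fixed nondegenerate quadratic form in $(z,\xi,\eta)$ by a function with bounded gradient. Hence $|\nabla\Psi_t|\ge c|(z,\xi,\eta)|-C$. We also have $\partial_\tau\Psi_t=\eps$ for large $|\tau|$, and $|\partial_t\Psi_t|\le C(1+|z|)$. This gives both conditions at infinity.

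The function $\Psi_0$ has exactly two critical points. They are nondegenerate and have values $c_0\pm\eps$. By~\eqref{eq_intH}, the only critical values of $\Psi_1$ are $c_1+A'\pm\eps$. Lemma~\ref{lem_persist} with $v=c_0-\eps$, together with~\eqref{eq_c}, gives $|A-A'|\le3\eps$. Since $\eps$ can be arbitrarily small, $A=A'$.\qed

\section{Proof of Theorem~\ref{thm_smooth}}

We use adapted charts at $p$ and at $h(p)$. By compactness and Lemma~\ref{lem_bilinear}, there is $r_0\in(0,1)$ such that for all $p$ and all $x\in W^u_\loc(p)$, $y\in W^s_\loc(p)$,
\begin{equation}\label{eq_match}
|h(x)\cdot h(y)-x\cdot y|\le CR^{2+\theta}\quad\text{if}\quad|x|,|y|,|h(x)|,|h(y)|\le R\le r_0.
\end{equation}
Note that this relation is symmetric in $h$ and $h^{-1}$.

\subsection{One good scale is enough}
Let $m_p(r)$ be the smallest number $m\ge1$ such that $|h(x)|\le mr$ for all $x\in W^u_\loc(p)\cup W^s_\loc(p)$ with $|x|\le r$.

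\begin{lemma}\label{lem_scale}
There is $c_*>0$ with the following property. Assume that $r\le r_0$ and that $m=m_p(r)$ satisfies $m^3r^\theta\le c_*$. Then for every $t\le r$ we have $m_p(t)\le4m$. Moreover, on the balls of radius $t$ in $W^u_\loc(p)$ and in $W^s_\loc(p)$, the map $h$ is within $Cm^4t^{1+\theta}$ of a linear map.
\end{lemma}

\begin{proof}
For small $c_*$ we have $mr\le r_0$, so~\eqref{eq_match} applies with $R=mr$. Let $e_1,\dots,e_d$ be the standard basis. Let $P$ and $Q$ be the matrices with columns $h(re_i)/r$, where $re_i$ is taken on the unstable leaf for $P$ and on the stable leaf for $Q$. Taking $y=re_i$ in~\eqref{eq_match}, we get
$$
Q^{\top}h(x)=x+O(m^3r^{1+\theta}),\qquad|x|\le r.
$$
In particular, $Q^\top P=I+O(m^3r^\theta)$. Hence $Q^\top$ is invertible, and its inverse $P(Q^\top P)^{-1}$ has norm $O(m)$. Thus
\begin{equation}\label{eq_linear}
h(x)=(Q^\top)^{-1}x+O(m^4r^{1+\theta}),\qquad|x|\le r.
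\end{equation}
It follows that $h(x)=\frac12h(2x)+O(m^4r^{1+\theta})$ for $|x|\le r/2$. The same holds on the stable leaf, so
$$
m_p(r/2)\le m(1+Cm^3r^\theta).
$$
Choose $c_*$ so small that the above argument works whenever $m^3r^\theta\le64c_*$, and that $\prod_{j\ge0}(1+8Cc_*2^{-j\theta})\le2$. By induction, $m_p(2^{-j}r)\le2m$ for all $j$. Hence $m_p(t)\le4m$ for all $t\le r$, and~\eqref{eq_linear} applies at every such scale.
\end{proof}

Call a point $p$ {\it good} if $\liminf_{r\to0}m_p(r)^3r^\theta=0$. The adapted charts and the maps $f_i$ are uniformly bi-Lipschitz, and the local leaves vary continuously. So there are constants $C$ and $C'$ such that, for small $r$,
$$
m_{f_1^{\pm1}p}(r/C)\le C'm_p(r),\qquad\limsup_{q\to p}m_q(r/C)\le C'm_p(r).
$$
The first inequality shows that the set of good points is invariant. The second shows that, if $p$ is good, then Lemma~\ref{lem_scale} applies at all points near $p$, with a common $r$ and a common bound on $m$. In particular, the set of good points is open.

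\subsection{Every point is good}
If some point is not good, then such points form a nonempty compact invariant set, which carries an ergodic measure. So it is enough to prove the following.

\begin{proposition}\label{prop_good}
For any ergodic measure $\mu$ of $f_1$, almost every point is good.
\end{proposition}

Let $\Sigma=\{w_1<\dots<w_k\}$ consist of all positive Lyapunov exponents of $(f_1,\mu)$ and of $(f_2,h_*\mu)$. Given $\eps$, let $\ell(p)$ be the maximum of the functions from Lemma~\ref{lem_pesin} for $f_1^{\pm1}$ at $p$ and for $f_2^{\pm1}$ at $h(p)$. Below, the constants implicit in $O(\eps)$ depend only on $\Sigma$.

We say that $h$ {\it respects} $w\in\Sigma$ if, for almost every $p$ and for all $y$ in $W^s(p)$ or in $W^u(p)$,
$$
\nu(y)\ge w\quad\Longleftrightarrow\quad\nu(h(y))\ge w.
$$
This property provides test points for~\eqref{eq_match}.

\begin{lemma}\label{lem_test}
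Assume that $h$ respects $w$, and let $\delta\in(0,1/4)$. For every sufficiently small $\eps$ there is $R_0>0$ such that the following holds for almost every $p$. If $v\in E^s_w(p)$, $0<|v|=R\le R_0$ and $\ell(p)\le R^{-2\eps/w_1}$, then there is $Y\in W^s_\loc(p)$ with
$$
|Y-v|\le R^{1+\delta/2},\qquad|h(Y)|\le R^{1-2\delta}.
$$
The same is true on unstable leaves, and for $h^{-1}$.
\end{lemma}

\begin{proof}
Let $n=\lfloor(1-\delta)w^{-1}\log(1/R)\rfloor$, so that $e^{-wn}$ is comparable to $R^{1-\delta}$. Put $q=f_1^{-n}p$ and $v_0=Df_1^{-n}v$. Then $\ell(q)\le R^{-O(\eps)}$. By Lemma~\ref{lem_pesin}(1),
$$
|v_0|\le R^{\delta-O(\eps)}\le1/\ell(q).
$$
Let $y_0\in W^s_\loc(q)$ be the point given by Lemma~\ref{lem_pesin}(4) for $v_0$, and put $Y=f_1^ny_0$. Then $|y_0|\le2|v_0|$, and
$$
|Y-v|\le\ell(q)e^{-(w-\eps)n}|v_0|^2\le R^{1+\delta-O(\eps)}\le R^{1+\delta/2}.
$$
By assumption, $\nu(h(y_0))\ge w$. By H\"older continuity, $|h(y_0)|\le CR^{\theta\delta-O(\eps)}\le1/\ell(q)$. Lemma~\ref{lem_pesin}(3), applied to $f_2$, now gives $|h(Y)|\le e^{-(w-\eps)n}\le R^{1-2\delta}$.
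\end{proof}

\begin{lemma}\label{lem_rates}
The conjugacy respects every $w\in\Sigma$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_pesin}(2), all finite rates belong to $\Sigma$. In particular, $h$ respects $w_1$. Assume that it respects $w=w_j$, where $j<k$. In view of the symmetries $h\leftrightarrow h^{-1}$ and $s\leftrightarrow u$, it suffices to rule out, for almost every $p$, a point $y\in W^s(p)$ with $\nu(y)=w$ and $\nu(h(y))\ge w_{j+1}$.

Choose $c\in(0,\theta]$ with $(1+c)w<w_{j+1}$. Put $\delta=c/10$ and take $\eps$ much smaller than $\delta$. Write $y_n=f_1^ny$ and $R=e^{-wn}$. By Lemma~\ref{lem_pesin}(2), there are arbitrarily large $n$ for which
$$
|y_n|\le R^{1-\eps},\quad|\pi^s_wy_n|\ge R^{1+\eps},\quad|h(y_n)|\le R^{1+c},\quad\ell(f_1^np)\le R^{-2\eps/w_1}.
$$
Let $e$ be the unit vector in the direction of $\pi^s_wy_n$. Then $\pi^u_we\cdot y_n=|\pi^s_wy_n|$ and $|\pi^u_we|\le\ell(f_1^np)$. Rescaling $\pi^u_we$, we find $v\in E^u_w(f_1^np)$ with $|v|=R$ and $v\cdot y_n\ge R^{2+O(\eps)}$. Let $X\in W^u_\loc(f_1^np)$ be the point given by Lemma~\ref{lem_test} for $v$. Then
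$$
X\cdot y_n\ge R^{2+O(\eps)}-R^{2+\delta/2-\eps}\ge R^{2+\delta/4}.
$$
On the other hand, \eqref{eq_match} at the scale $R^{1-2\delta}$ gives
$$
|X\cdot y_n|\le|h(X)|\,|h(y_n)|+CR^{(2+\theta)(1-2\delta)}\le R^{2+c-2\delta}+CR^{2+\theta-6\delta}\le CR^{2+4\delta}.
$$
For large $n$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_good}]
Put $\delta=\theta/10$ and fix a typical point $p$. Choose a basis $v_1,\dots,v_d$ of $E^s(h(p))$ which consists of unit vectors from the Oseledets spaces. By Lemma~\ref{lem_rates}, we can apply Lemma~\ref{lem_test} to $h^{-1}$ and the vectors $Rv_i$ for all small $R$. We obtain points $y_i\in W^s_\loc(p)$ with
$$
h(y_i)=Rv_i+o(R),\qquad|y_i|\le R^{1-2\delta}.
$$
Put $r=R^{1+3\delta}$. Suppose that $x\in W^u_\loc(p)$ satisfies $|x|\le r$ and $|h(x)|\le R$. Then~\eqref{eq_match} gives
$$
|h(x)\cdot h(y_i)|\le R^{2+\delta}+CR^{2+\theta-6\delta}\le CR^{2+\delta},\qquad i=1,\dots,d.
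$$
The vectors $h(y_i)/R$ converge to a basis, so $|h(x)|\le C(p)R^{1+\delta}<R$ for small $R$. Thus $|h(x)|$ never equals $R$ on the ball $|x|\le r$. By connectedness, it is less than $R$ on the whole ball.

The same argument works on the stable leaf. Hence $m_p(r)\le R^{-3\delta}$, and $m_p(r)^3r^\theta\le R^{\theta-9\delta}\to0$ as $R\to0$.
\end{proof}

Now all points are good. By compactness and Lemma~\ref{lem_scale}, on every small ball of radius $t$ in a stable or an unstable leaf, $h$ is within $Ct^{1+\theta}$ of an affine map with bounded linear part. Changes of charts on the leaves contribute only $O(t^2)$. By Campanato's criterion, $h$ is uniformly $C^{1+\theta}$ along both foliations, and by Journ\'e's Lemma it is $C^{1+\theta}$.

Letting $R\to0$ in~\eqref{eq_match}, we see that $Dh$ preserves the symplectic pairing of $E^u$ with $E^s$. Since these bundles are Lagrangian, $h^*\omega_2=\omega_1$. In particular, $h$ is a diffeomorphism.

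\subsection{Bootstrap}
Repeated application of the next lemma shows that $h$ is $C^\infty$. This completes the proof of Theorem~\ref{thm_smooth}.

\begin{lemma}
If $h$ is $C^\gamma$ for a non-integer $\gamma\ge1+\theta$, then it is $C^{\gamma'}$ for every non-integer $\gamma'\le\gamma+\theta/2$.
\end{lemma}

\begin{proof}
We work in fixed Darboux charts. Given $p$, apply bounded affine symplectic maps which move $p$ and $h(p)$ to the origin and the invariant subspaces at these points to the coordinate planes. By Campanato's criterion, it suffices to approximate $h$ within $O(r^{\gamma+\theta/2})$ on the cube $[-r/2,r/2]^{2d}$ by a polynomial of bounded degree. All estimates below hold for $|z|=O(r)$, uniformly in $p$.

Write $h=J+E$, where $J$ is the Taylor polynomial of degree $\lfloor\gamma\rfloor$. Then $E=O(r^\gamma)$ and $DE=O(r^{\gamma-1})$. We encode $E$ by the $1$-form
$$
\beta=\omega_0(E,dJ),\qquad\beta=O(r^\gamma),\quad D\beta=O(r^{\gamma-1}).
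$$

{\it Step 1: an approximate primitive.} Let $\lambda_0=\frac12\omega_0(z,dz)$. Since $h$ is $C^1$ and symplectic, $h^*\lambda_0-\lambda_0$ is the differential of a $C^1$ function. Also,
$$
h^*\lambda_0=J^*\lambda_0+\beta+E^*\lambda_0+\tfrac12d\big(\omega_0(J,E)\big).
$$
The closed polynomial form $\omega_0-J^*\omega_0$ is $O(r^{\gamma-1})$. Its radial primitive $\alpha$ is a polynomial form of bounded degree, with bounded coefficients, and $\alpha=O(r^\gamma)$. It follows that there is a $C^1$ function $\chi$ with $\chi(0)=0$ and
\begin{equation}\label{eq_chi}
d\chi=\beta-\alpha+E^*\lambda_0=\beta-\alpha+O(r^{2\gamma-1}).
\end{equation}
In particular, $d\chi=O(r^\gamma)$.

{\it Step 2: restriction to the leaves.} Let $L=\{s=\nabla G(u)\}$ be the unstable leaf through a point $(0,y)$, and let $\{s=\nabla G'(u)\}$ be its image. We use subscripts $u$ and $s$ for components, and put $\mathcal H=D^2G'(h_u)$. On $L$ we have $h_s=\nabla G'(h_u)$. Therefore
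$$
E_s-\mathcal HE_u=\nabla G'(J_u)-J_s+O(r^{2\gamma}),\qquad dh_s|_L=\mathcal H\,dh_u|_L.
$$
Since $\mathcal H$ is symmetric, $\omega_0(E,dh)=(E_s-\mathcal HE_u)\cdot dh_u$ on $L$. Replacing $dh$ by $dJ$, we obtain
$$
\beta|_L=\big(\nabla G'(J_u)-J_s\big)\cdot dJ_u+O(r^{2\gamma-1}).
$$
The main term has uniformly bounded derivatives of every order, and so do $\alpha$ and $G$. Integrate~\eqref{eq_chi} along $L$ over rays from $u=0$, and apply Taylor's formula. We find that $\chi(u,\nabla G(u))$ is within $O(r^{2\gamma})$ of a polynomial in $u$ of degree at most $N=\lceil2\gamma\rceil$.

Now $\nabla G(u)=y+O(r^{1+\theta})$, $d\chi=O(r^\gamma)$ and $2\gamma\ge\gamma+1+\theta$. So, for each $y$, the function $\chi(\cdot,y)$ is within $O(r^{\gamma+1+\theta})$ of a polynomial of degree at most $N$. Using stable leaves, we get the same for the functions $\chi(x,\cdot)$.

{\it Step 3: interpolation.} Let $I_u$ and $I_s$ be the Lagrange interpolation operators in the variables $u$ and $s$ on the uniform grid of $(N+1)^d$ points in $[-r,r]^d$. Their norms on continuous functions do not depend on $r$. The polynomial $P=I_uI_s\chi$ satisfies
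\begin{equation}\label{eq_P}
\chi-P=(\chi-I_u\chi)+I_u(\chi-I_s\chi)=O(r^{\gamma+1+\theta})
\end{equation}
on $[-r,r]^{2d}$. Since $P=O(r^{\gamma+1})$ and its degree is bounded, the polynomial form $\beta_0=\alpha+dP$ satisfies $\beta_0=O(r^\gamma)$ and $D\beta_0=O(r^{\gamma-1})$.

Take a segment of length $l=r^{1+\theta/2}$ which starts in $[-r/2,r/2]^{2d}$. By~\eqref{eq_chi} and~\eqref{eq_P}, the integral of $\beta-\beta_0$ over it is $O(r^{\gamma+1+\theta}+lr^{2\gamma-1})$. The coefficients of $\beta-\beta_0$ vary along it by $O(lr^{\gamma-1})$. Since the direction of the segment is arbitrary, on the smaller cube we have
$$
\beta-\beta_0=O\big(r^{\gamma+1+\theta}/l+r^{2\gamma-1}+lr^{\gamma-1}\big)=O(r^{\gamma+\theta/2}).
$$
Finally, $DJ=Dh(0)+O(r)$, and $Dh(0)$ has a uniformly bounded inverse. Thus $E=\Lambda\beta+O(r^{\gamma+1})$ for a bounded constant matrix $\Lambda$. We conclude that $h=J+\Lambda\beta_0+O(r^{\gamma+\theta/2})$, as required.
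\end{proof}

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor_data}]
By Theorem~\ref{thm_main}, the differential $Dh$ is a continuous symplectic conjugacy between the derivative cocycles. This gives the first assertion. For the second, take $f_1=f_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_bilag}]
By Theorem~\ref{thm_area}, the homeomorphism $h$ matches areas. The area functions are now smooth, so they can be used as matching functions in the manner of~\cite{FO,GRH1}.

Fix $p$ and use adapted charts. By the proof of Lemma~\ref{lem_bilinear}, the mixed Hessians of $A_p$ and $A_{h(p)}$ at the origin are equal to the identity. Hence, for small $t>0$, the functions $A_{h(p)}(\cdot,te_i)$, $i=1,\dots,d$, are local coordinates on $W^u_\loc(h(p))$ near $h(p)$. Their compositions with $h$ are the smooth functions $A_p(\cdot,h^{-1}(te_i))$. So $h$ is smooth on $W^u_\loc(p)$ near $p$, and similarly on $W^s_\loc(p)$.

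The map $(x,y)\mapsto[x,y]$ is a smooth chart, and $h([x,y])=[h(x),h(y)]$. Hence $h$ is smooth. Comparing the mixed Hessians shows that $Dh(p)$ is symplectic.
\end{proof}

\begin{remark}\label{rem_example}
In Theorem~\ref{thm_main} it is not enough to assume that $h$ preserves volume. The following example is a symplectic version of the skew products of de la Llave~\cite{dlL}. Let $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $V(a)=\eps\cos2\pi a_1$ with small $\eps>0$. The maps
$$
f_1(a,b)=\big(Ba,\,B^{-1}(b+\nabla V(a))\big),\qquad f_2(a,b)=(Ba,\,B^{-1}b)
$$
are Anosov symplectomorphisms of $(\T^2\times\T^2,\,db_1\wedge da_1+db_2\wedge da_2)$. They are conjugate via the volume preserving homeomorphism $h(a,b)=(a,b+\psi(a))$, where $\psi$ is the continuous solution of $\psi=\nabla V+B\,\psi\circ B$.

Let $e$ be an eigenvector of $B$ with eigenvalue $\varrho<1$. Then
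$$
e\cdot\psi=\sum_{n\ge0}\varrho^n(\partial_eV)\circ B^n.
$$
The Fourier coefficient of this function at $k_n=B^n(1,0)$ is comparable in modulus to $1/|k_n|$. Hence $h$ is not Lipschitz.
\end{remark}

\begin{thebibliography}{GRH2}

\bibitem[BP]{BP} L. Barreira, Ya. Pesin, {\it Nonuniform hyperbolicity.} Cambridge University Press, 2007.

\bibitem[BHS]{BHS} L. Buhovsky, V. Humili\`ere, S. Seyfaddini, {\it A $C^0$ counterexample to the Arnold conjecture.} Invent. Math. 213 (2018).

\bibitem[BO]{BO} L. Buhovsky, E. Opshtein, {\it Some quantitative results in $C^0$ symplectic geometry.} Invent. Math. 205 (2016).

\bibitem[Ca]{Ca} S. Campanato, {\it Propriet\`a di una famiglia di spazi funzionali.} Ann. Scuola Norm. Sup. Pisa 18 (1964).

\bibitem[dlL]{dlL} R. de la Llave, {\it Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems.} Comm. Math. Phys. 150 (1992).

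\bibitem[EH]{EH} I. Ekeland, H. Hofer, {\it Symplectic topology and Hamiltonian dynamics.} Math. Z. 200 (1989).

\bibitem[FO]{FO} J. Feldman, D. Ornstein, {\it Semirigidity of horocycle flows over compact surfaces of variable negative curvature.} Ergodic Theory Dynam. Systems 7 (1987).

\bibitem[GG]{GG} J.-M. Gambaudo, \'E. Ghys, {\it Enlacements asymptotiques.} Topology 36 (1997).

\bibitem[GRH1]{GRH1} A. Gogolev, F. Rodriguez Hertz, {\it Smooth rigidity for higher dimensional contact Anosov flows.} arXiv, 2022.

\bibitem[GRH2]{GRH2} A. Gogolev, F. Rodriguez Hertz, {\it Symplecto-rigidity and bootstrap for Anosov symplectomorphisms and contact Anosov flows.} arXiv:2609.10769.

\bibitem[Gu]{Gu} S. Guillermou, {\it Sheaves and symplectic geometry of cotangent bundles.} Ast\'erisque 440 (2023).

\bibitem[Ha]{Ha} U. Hamenst\"adt, {\it Regularity of time-preserving conjugacies for contact Anosov flows with $C^1$-Anosov splitting.} Ergodic Theory Dynam. Systems 13 (1993).

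\bibitem[J]{J} J.-L. Journ\'e, {\it A regularity lemma for functions of several variables.} Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KH]{KH} A. Katok, B. Hasselblatt, {\it Introduction to the modern theory of dynamical systems.} Cambridge University Press, 1995.

\bibitem[LS]{LS} F. Laudenbach, J.-C. Sikorav, {\it Persistance d'intersection avec la section nulle au cours d'une isotopie hamiltonienne dans un fibr\'e cotangent.} Invent. Math. 82 (1985).

\bibitem[MO]{MO} C. Membrez, E. Opshtein, {\it $C^0$-rigidity of Lagrangian submanifolds and punctured holomorphic discs in the cotangent bundle.} arXiv:1712.06404.

\bibitem[R]{R} D. Ruelle, {\it Ergodic theory of differentiable dynamical systems.} Publ. Math. IH\'ES 50 (1979).

\bibitem[Si]{Si} J.-C. Sikorav, {\it Probl\`emes d'intersections et de points fixes en g\'eom\'etrie hamiltonienne.} Comment. Math. Helv. 62 (1987).

\end{thebibliography}

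\end{document}
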